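\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\F{\mathcal F}
\def\OO{\mathcal O}
\def\til{\widetilde}
\def\crr{\operatorname{cr}}

\title[Hyperbolic manifolds with no smooth taut foliation]
{Tautly foliated hyperbolic $3$--manifolds with no smooth taut foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every integer $n$ with $|n|\ge 5$, the hyperbolic
$3$--manifold obtained by $n$--surgery on the figure-eight knot has no
co-orientable taut foliation of class $C^2$, although it has one which is
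$C^{1+a}$ for every $a<1$. When $n$ is odd, every $C^2$ foliation of this
manifold has a Reeb component. Thus Calegari's leafwise smoothing theorem
\cite{Ca01} has no transverse analogue for hyperbolic manifolds, even if one
may replace the foliation by an unrelated one. The main step is a rigidity
theorem: if a contact structure on a hyperbolic $3$--manifold has one Reeb
flow which is Anosov and another which is transverse to a taut foliation,
then that foliation is $\R$--covered and semiconjugate to the Anosov
foliation.
\end{abstract}

\maketitle

\section{Basic notions}

Throughout, $M$ is a closed, connected, orientable $3$--manifold,
$\Gamma=\pi_1(M)$, and foliations have codimension one.

\begin{defn}
A foliation is {\em of class $C^r$}, for a real number $r\ge 1$, if it has an
atlas of foliation charts which are $C^r$ diffeomorphisms. When no class is
specified, we ask only that the leaves be $C^1$ and that their tangent planes
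vary continuously.
\end{defn}

The last requirement costs nothing. Calegari \cite{Ca01} proved that any
topological foliation of $M$ can be isotoped to satisfy it, with $C^\infty$
leaves. By Hart \cite{Ha83}, a $C^2$ foliation is $C^2$ diffeomorphic to one
tangent to a $C^2$ plane field, so the two customary meanings of ``$C^2$''
agree for our purposes.

\begin{defn}
A foliation is {\em taut} if some closed transversal meets every leaf.
\end{defn}

On a hyperbolic manifold, a co-orientable foliation is taut exactly when it
has no Reeb component; see \cite[Chapter 4]{Ca07}.

A given taut foliation need not be conjugate to a smooth one. The more
serious question is whether a manifold which carries a taut foliation must
carry {\em some} smooth taut foliation; see \cite{KR15} for a discussion.

\begin{exa}
If $M$ is hyperbolic and $b_1(M)>0$, then $M$ has a $C^\infty$ taut foliation,
by Gabai \cite{Ga83}. In the other direction, Brittenham, Naimi and Roberts
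\cite{BNR97} found graph manifolds for which the $C^0$ and $C^2$ existence
problems have different answers. Their argument depends on the decomposition
along tori into Seifert fibered pieces.
\end{exa}

To our knowledge, no hyperbolic manifold was known to separate the two
problems. Theorem~\ref{main} gives infinitely many.

We fix some notation for leaf spaces. Let $M=\HH^3/\Gamma$, and let $\F$ be a
co-oriented taut foliation of $M$. By Novikov's theorem, which holds in this
regularity (see \cite[Chapter 4]{Ca07}), leaves are $\pi_1$--injective and
closed transversals are essential. The leaves of the lifted foliation
$\til\F$ are properly embedded planes, and each meets a transverse arc at most
once. The {\em leaf space} $L$ of $\til\F$ is a connected $1$--manifold,
possibly non-Hausdorff.

Write $\lambda<\mu$ if a positively oriented transversal runs from $\lambda$
to $\mu$. This is a $\Gamma$--invariant partial order on $L$. The complement
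of $\lambda$ in $L$ has two components, the {\em half-spaces} $\lambda^+$ and
$\lambda^-$. The first contains all leaves above $\lambda$, and the second all
leaves below. We use two facts repeatedly.
\begin{enumerate}
\item[(L1)] If $\lambda\neq\mu$, then $\mu$ and the half-space of $\mu$ which
misses $\lambda$ lie in a single half-space of $\lambda$.
\item[(L2)] For all $\lambda,\mu\in L$, some $\Gamma$--translate of $\mu$ is
below $\lambda$, and some translate is above $\lambda$.
\end{enumerate}
The first holds by connectedness. For the second, lift a closed transversal
which meets every leaf.

\begin{defn}
$\F$ {\em branches downward} if two incomparable leaves of $\til\F$ have a
common upper bound, and {\em branches upward} if two incomparable leaves have
a common lower bound. It is {\em $\R$--covered} if $L$ is homeomorphic to
$\R$.
\end{defn}

If $\F$ branches in neither direction, comparability is an equivalence
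relation with open classes. Then $L$ is totally ordered, and $\F$ is
$\R$--covered.

\section{Some Anosov dynamics}

\begin{defn}
In this paper, a {\em skew flow} is a smooth Anosov flow $\phi$ on a closed
hyperbolic $3$--manifold whose weak stable and weak unstable foliations are
co-orientable and $\R$--covered.
\end{defn}

Let $\til\phi$ be the lift of a skew flow to $\HH^3$, and let $\OO$ be its
space of orbits. A point $o\in\OO$ is {\em periodic} if it covers a closed
orbit. In that case $h_o\in\Gamma$ denotes the generator of its stabilizer
which moves points of $o$ forward. The following description is due to Fenley
\cite{Fe94} and Barbot \cite{Ba95}; see also \cite{BM25}.
\begin{enumerate}
\item[(A1)] The space of weak stable leaves of $\til\phi$ can be identified
with $\R$ so that $\Gamma$ acts by increasing homeomorphisms commuting with
$y\mapsto y+1$. Every orbit of this action is dense.
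\item[(A2)] $\OO$ is equivariantly homeomorphic to the strip
$\{(x,y):x<y<x+1\}$ with the diagonal action. Weak stable leaves are given by
$y=\text{const}$, and weak unstable leaves by $x=\text{const}$.
\item[(A3)] Periodic points are dense in $\OO$. If a weak leaf has nontrivial
stabilizer, then it contains exactly one periodic point $o$, and its
stabilizer is generated by $h_o$.
\end{enumerate}
We call the action in (A1) the {\em skew action}. If $o=(x,y)$ is periodic,
then $h_o^k$ converges to the constant $y$ on $(x,x+1)$ as $k\to+\infty$,
because strong unstable leaves shrink in backward time.

\begin{lem}\label{reverse}
Let $o$ be periodic. Then $h_o$ is not a proper power, and $h_o^{-1}=h_{o'}$
for some periodic $o'$.
\end{lem}
\begin{proof}
This is well known. Let $o=(x,y)$. A root of $h_o$ is an increasing
homeomorphism for which $y$ is periodic. So it fixes $y$, and lies in
$\langle h_o\rangle$. The point $o'=(y,x+1)$ is fixed by $h_o$, and $h_{o'}$
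fixes $y$; hence $h_{o'}=h_o^{\pm1}$. The sign is negative, since $x+1$ is
attracting for $h_{o'}$ but not for $h_o$.
\end{proof}

For a quadruple $q=(q_1<q_2<q_3<q_4)$ of real numbers, put
$$\crr(q)=\log\frac{(q_3-q_1)(q_4-q_2)}{(q_3-q_2)(q_4-q_1)}.$$

\begin{lem}\label{distortion}
Let $f$ be an increasing $C^2$ diffeomorphism of $\R$, and $Z$ a compact
interval. There is a nondecreasing function $\omega$, with
$\omega(\epsilon)\to0$ as $\epsilon\to0$, such that
$$|\crr(fq)-\crr(q)|\le |J|\,\omega(|J|)$$
whenever $J=[q_1,q_4]\subset Z$.
\end{lem}
\begin{proof}
The function $\Delta(a,b)=\log\int_0^1 f'(a+t(b-a))\,dt$ is $C^1$. For
$a\ne b$ it is the logarithm of the difference quotient of $f$. Therefore
$$\crr(fq)-\crr(q)=\int_{q_1}^{q_2}
\bigl(\partial_a\Delta(a,q_4)-\partial_a\Delta(a,q_3)\bigr)\,da.$$
Let $\omega$ be the modulus of continuity of $\partial_a\Delta$ on
$Z\times Z$.
\end{proof}

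The next proposition is a form of the rigidity theorem of Ghys \cite{Gh93},
and the plan of producing an invariant projective structure is his. We give a
proof because we must allow an arbitrary invariant $C^2$ structure on the leaf
space, unrelated to the smooth structure of the flow.

\begin{prop}\label{notC2}
The skew action is not topologically conjugate to an action by $C^2$
diffeomorphisms.
\end{prop}
\begin{proof}
Suppose $\Gamma$ acts by $C^2$ diffeomorphisms in some increasing coordinate
$s\colon\R\to\R$. Lengths, derivatives and cross-ratios will be measured in
this coordinate.

\medskip
{\em Step 1: a hyperbolic fixed point.} We use the standard argument for
Sacksteder's theorem \cite{Sa65}. By (A3) there are periodic points
$o_i=(x_i,y_i)$, $i=1,2$, with $y_1\ne y_2$, and a compact interval $J$ which
contains both $y_i$ in its interior and lies in both intervals $(x_i,x_i+1)$.
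Suitable powers $a_i$ of $h_{o_i}$ map $J$ to disjoint subintervals of $J$.
The $2^m$ positive words of length $m$ in $a_1,a_2$ then map $J$ to disjoint
subintervals. So for a uniformly random sequence of indices, the product
$w_m=a_{i_m}\cdots a_{i_1}$ has expected value of $|w_mJ|$ at most
$2^{-m}|J|$.

Choose a sequence with $\sum_m|w_mJ|<\infty$. Since $\log a_i'$ is Lipschitz
on $J$, the oscillation of $\log w_m'$ on $J$ is bounded independently of $m$.
Hence $\sup_J w_m'\to0$, and some $w_m$ has a fixed point $y_0$ with
derivative less than $1$. By (A3), $w_m$ is a power of $h=h_o$ for a periodic
point $o=(x_0,y_0)$. Since $y_0$ is attracting for $h$, we get
$\tau:=h'(y_0)<1$.

Put $U=(x_0,x_0+1)$. The product $\prod_{k\ge0}\bigl(h'(h^ky)/\tau\bigr)$
converges locally uniformly on $U$ to a positive function. So
$$u(y)=\lim_{k\to\infty}\tau^{-k}\bigl(s(h^ky)-s(y_0)\bigr)$$
is continuous and strictly increasing on $U$. Write $\crr_u$ for the
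cross-ratio in the coordinate $u$. For every quadruple $q$ in $U$ we have
\begin{equation}\label{koenigs}
\crr_u(q)=\lim_{k\to\infty}\crr(h^kq).
\end{equation}

\medskip
{\em Step 2: if $\gamma\in\Gamma$ and $q$ lies in $U\cap\gamma^{-1}U$, then
$\crr_u(\gamma q)=\crr_u(q)$.} Now let $J=[q_1,q_4]$, and let $I$ be the closed
interval with endpoints $x_0$ and $\gamma^{-1}x_0$. By (A2),
$I\times J\subset\OO$. Lift $I\times\{q_1\}$ to a path in $\HH^3$, and extend
along strong unstable leaves to a continuous section
$\Sigma\colon I\times J\to\HH^3$. Put $\Sigma_t=\til\phi_{-t}\circ\Sigma$. As
$t\to\infty$, the lengths of the arcs $\Sigma_t(\{x\}\times J)$ tend to $0$,
uniformly in $x\in I$.

The points $\Sigma(x_0,q_1)$ and $\gamma\Sigma(\gamma^{-1}x_0,q_1)$ lie in the
weak unstable leaf of $o$, so their backward orbits are asymptotic to $o$.
Hence there are a compact set $\Omega\subset\HH^3$ and integers
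$k(t),k'(t)\to\infty$ such that, for all $t\ge0$,
$$h^{k(t)}\Sigma_t(x_0,q_1)\in\Omega,\qquad
h^{k'(t)}\gamma\,\Sigma_t(\gamma^{-1}x_0,q_1)\in\Omega.$$
Enlarge $\Omega$ so that its translates cover $\HH^3$. The set
$E=\{e\in\Gamma: e\Omega\cap\Omega\neq\emptyset\}$ is finite.

Fix a large $t$. The path $\Sigma_t(I\times\{q_1\})$ is covered by the finitely
many translates of $\Omega$ which meet it. By connectedness there are
{\em distinct} elements
$$g_0=h^{k(t)},\ g_1,\ \dots,\ g_m=h^{k'(t)}\gamma$$
and points $\xi_i\in I$ with $g_{i+1}g_i^{-1}\in E$ and
$g_i\Sigma_t(\xi_i,q_1)\in\Omega$. The arc $g_i\Sigma_t(\{\xi_i\}\times J)$ is
short, lies in the closed $1$--neighborhood $\Omega'$ of $\Omega$, and projects
to $g_iJ$ in the stable leaf space. So the intervals $g_iJ$ lie in a compact
interval $Z$ independent of $t$. By uniform continuity of the projection on
$\Omega'$, the number $\epsilon(t)=\max_i|g_iJ|$ tends to $0$.

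We claim that these intervals have bounded multiplicity. Cover $\Omega'$ by
$b$ boxes for the weak stable foliation, so small that two points of one
plaque stay within distance $1$ under the forward flow. A leaf meets each box
in at most one plaque. Let $E'$ be the finite set of $e\in\Gamma$ for which
$e\Sigma(I\times J)$ comes within distance $1$ of $\Sigma(I\times J)$. Neither
$b$ nor $E'$ depends on $t$.

Fix $y\in Z$. For each $i$ with $y\in g_iJ$, the point
$$p_i=g_i\Sigma_t(\xi_i,g_i^{-1}y)\in\Omega'$$
lies in the stable leaf $y$, and $\til\phi_t(p_i)\in g_i\Sigma(I\times J)$. If
$p_i$ and $p_j$ are in the same box, then they are in the same plaque, and so
$g_i^{-1}g_j\in E'$. As the $g_i$ are distinct, $y$ lies in at most $b\,\#E'$
of the intervals. This proves the claim.

Apply lemma~\ref{distortion} to the finitely many elements of $E$. We obtain
$$|\crr(g_mq)-\crr(g_0q)|\le\sum_i|g_iJ|\,\omega(\epsilon(t))
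\le b\,\#E'\,|Z|\,\omega(\epsilon(t)).$$
The right side tends to $0$. By \eqref{koenigs}, the left side tends to
$|\crr_u(\gamma q)-\crr_u(q)|$.

\medskip
{\em Step 3: the contradiction.} By (A1), the charts
$u\gamma\colon\gamma^{-1}U\to\R$ cover $\R$. By Step 2, they define a
$\Gamma$--invariant real projective structure. Its developing map embeds $\R$
in the universal cover of $\R P^1$, and is equivariant for a homomorphism
$\rho\colon\Gamma\to G=\til{PSL}(2,\R)$.

Suppose $\rho(\gamma_j)\to1$ for a sequence of distinct elements $\gamma_j$.
Then $\gamma_j$ tends to the identity on $\R$, so $\gamma_jo\to o$. The set
$\Gamma o$ is discrete in $\OO$, since $o$ covers a closed orbit. So
$\gamma_j\in\langle h\rangle$ for large $j$. But distinct powers of $h$ cannot
tend to the identity on $U$.

It follows that $\rho$ has discrete image and finite kernel. The kernel is
trivial because $\Gamma$ is torsion-free. Since $G$ is homeomorphic to $\R^3$,
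the $3$--manifold $\rho(\Gamma)\backslash G$ is homotopy equivalent to $M$, and
so is closed. A closed manifold of this form is Seifert fibered \cite{Sc83},
and cannot have the fundamental group of a hyperbolic manifold.
\end{proof}

\section{Coarsely transverse foliations}

In this section $\phi$ is a skew flow on $M=\HH^3/\Gamma$, and $\F$ is a
co-oriented taut foliation of $M$ with leaf space $L$.

\begin{defn}
$\F$ is {\em coarsely transverse} to $\phi$ if there is a constant $C$ with the
following property. Every closed orbit of $\phi$ of period $T$, prime or not,
is freely homotopic to a loop of length at most $CT$ which is positively
transverse to $\F$.
\end{defn}

We assume this until the end of the section. The definition says nothing
about where the transverse loops lie. The next lemma uses hyperbolic geometry
to locate them. Write $o\to o'$ if the unstable leaf of $o$ meets the stable
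leaf of $o'$. For $o=(x,y)$ and $o'=(x',y')$, this means $y'\in(x,x+1)$.

\begin{lem}\label{locate}
Let $o_1,o_2$ be periodic, and put $h_i=h_{o_i}$. There is a compact set
$B\subset\HH^3$ with the following property. For every $g\in\Gamma$ with
$o_1\to go_2$, there are $j,k\ge0$ and a positive transversal to $\til\F$ from
$h_1^{-j}B$ to $gh_2^{k}B$.
\end{lem}
\begin{proof}
Let $T_i$ be the prime period of $o_i$. Let $A_i\subset\HH^3$ be the axis of
$h_i$, let $\ell_i$ be its translation length, and choose $p_i\in A_i$. Choose
$D$ with
\begin{equation}\label{D}
\min(\ell_1,\ell_2)\cosh D>2C(T_1+T_2).
\end{equation}
Let $B$ be the union of the closed balls of radius $D+1+\ell_i$ about $p_i$.
This does not depend on $g$.

Now fix $g$. By (A1) there is $g'$ with $o_2\to g'o_1$. For large $N$ consider
$$w=gh_2^Ng'h_1^N.$$
Below, $O(1)$ denotes a quantity bounded independently of $N$. The bound may
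depend on $g$ and $g'$.

Let $a$ be the orbit of $\til\phi$ which is backward asymptotic to $o_1$ and
forward asymptotic to $go_2$. Let $b$ be the corresponding orbit from $o_2$ to
$g'o_1$. In the sequence
$$\dots,\ a,\ gh_2^Nb,\ wa,\ wgh_2^Nb,\ \dots$$
each orbit is forward asymptotic to the periodic orbit from which the next one
leaves. Jump from each orbit to the next halfway along the stretch where both
follow that periodic orbit. This gives a $w$--invariant pseudo-orbit of period
$N(T_1+T_2)+O(1)$, whose jumps tend to $0$ as $N\to\infty$.

By the Anosov closing lemma, for large $N$ the conjugacy class of $w$ contains
a closed orbit of period at most $2N(T_1+T_2)$. So there is a positive
transversal $c\colon\R\to\HH^3$ with $c(t+1)=wc(t)$, one period of which has
length at most $2CN(T_1+T_2)$.

Next we find the axis $A$ of $w$. The backward endpoint of $A_1$ differs from
the forward endpoint of $gA_2$. Otherwise, by discreteness, a positive power of
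$h_{go_2}=gh_2g^{-1}$ equals a negative power of $h_1$. This element fixes the
unstable leaf of $o_1$ and the stable leaf of $go_2$, so it fixes $a$. By (A3)
we get $o_1=a=go_2$, and so $h_{go_2}=h_1$, which is absurd. In the same way,
the backward endpoint of $A_2$ differs from the forward endpoint of $g'A_1$.

Consider the geodesic segments
$$\sigma_1=[h_1^{-N}p_1,\,p_1],\qquad \sigma_2=[gp_2,\,gh_2^Np_2].$$
Join $\dots,\sigma_1,\sigma_2,w\sigma_1,w\sigma_2,\dots$ in order by geodesic
arcs. These arcs are translates of $[p_1,gp_2]$ and $[p_2,g'p_1]$. Every subarc
of length $N\min(\ell_1,\ell_2)$ of the resulting path lies in a translate of
one of two fixed paths. Each of these consists of two geodesic rays joined by
an arc, and has distinct endpoints at infinity, so it is a quasigeodesic.

By the local-to-global principle, for large $N$ our path is a quasigeodesic
with constants independent of $N$. It is $w$--invariant, so it stays within
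$O(1)$ of $A$. Geodesic segments in $\HH^3$ whose endpoints are a bounded
distance apart are exponentially close away from their ends. Hence $A$ contains
segments $\sigma_i'$, of length $N\ell_i-O(1)$ and within distance $1$ of
$\sigma_i$, such that $\sigma_1',\sigma_2',w\sigma_1'$ are disjoint and occur in
this order.

Let $P\colon\HH^3\to A$ be nearest point projection. Choose $t_0$ so that
$Pc(t_0)$ is the initial point of $\sigma_1'$. Then $Pc(t_0+1)$ is the initial
point of $w\sigma_1'$. So $c|_{[t_0,t_0+1]}$ has a subarc $c_1$ with
$P(c_1)=\sigma_1'$, and a later subarc $c_2$ with $P(c_2)=\sigma_2'$.

Outside the $D$--neighborhood of $A$, the map $P$ shrinks lengths by a factor
of at least $\cosh D$. If $c_i$ avoided this neighborhood, we would have
$$(N\ell_i-O(1))\cosh D\le 2CN(T_1+T_2),$$
which contradicts \eqref{D} for large $N$. So $c$ passes within $D+1$ of
$\sigma_1$, and later within $D+1$ of $\sigma_2$. This is the required
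transversal.
\end{proof}

For an integer $r\ge1$, use the skew action to define
$$\Gamma_r=\{g\in\Gamma:\ y-r\le gy\le y+r\ \text{ for all }y\in\R\}.$$
The action commutes with integer translations, so $\Gamma_r$ is invariant under
inversion and under conjugation by $\Gamma$. For the same reason,
$|g(0)|\le r-1$ implies $g\in\Gamma_r$. In particular the sets $\Gamma_r$
exhaust $\Gamma$.

Fix a periodic point $o$, put $h=h_o$, and take $o'$ with $h_{o'}=h^{-1}$, by
lemma~\ref{reverse}. Since $h$ is represented by a positive transversal, there
is a leaf $\lambda_0$ with $\lambda_0<h\lambda_0$. Choose one compact set $B$
which satisfies lemma~\ref{locate} for all four choices of
$o_1,o_2\in\{o,o'\}$. Let $\beta\subset L$ be the set of leaves which meet $B$.
It is covered by finitely many compact transverse arcs.

\begin{lem}\label{compare}
For each $r$ there is a finite set $E_r\subset\Gamma$ such that the sets
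$$S_r^{\pm}=\bigcup_{e\in E_r}\ \bigcup_{j\ge0}\ eh^{\pm j}\beta$$
have the following property. For every $g\in\Gamma_r$ and any signs
$\epsilon,\epsilon'$, some leaf of $S_r^\epsilon$ is below some leaf of
$gS_r^{\epsilon'}$, and some leaf of $S_r^\epsilon$ is above some leaf of
$gS_r^{\epsilon'}$.
\end{lem}
\begin{proof}
Choose $o_i=(x_i,y_i)\in\{o,o'\}$ with $h_{o_1}^{-1}=h^\epsilon$ and
$h_{o_2}=h^{\epsilon'}$. By (A1), finitely many intervals $e(x_1,x_1+1)$ cover
$[y_2-r,y_2+r]$. Let $E_r$ consist of the identity and these elements $e$, for
all four choices of signs.

If $g\in\Gamma_r$, then $o_1\to e^{-1}go_2$ for some $e\in E_r$. Apply
lemma~\ref{locate} to $e^{-1}g$, and translate by $e$. This proves the first
assertion. For the second, apply the first to $g^{-1}$ with the signs
exchanged, and translate by $g$.
\end{proof}

From now on we use only lemma~\ref{compare} and the comparability of
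$\lambda_0$ with $h\lambda_0$. Both survive reversing the order on $L$.

\begin{lem}\label{bounded}
If $\F$ does not branch upward, then one of $S_r^+,S_r^-$ is bounded above. If
$\F$ does not branch downward, then one of them is bounded below.
\end{lem}
\begin{proof}
By symmetry it is enough to prove the first statement. The leaves above a given
leaf are totally ordered. So having a common upper bound is an equivalence
relation on $L$, and its classes are open. Hence every finite subset of $L$ is
bounded above, and so is $\beta$.

Choose a leaf $\nu$ above $\beta$, $\lambda_0$ and $h^{-1}\lambda_0$. Then $\nu$
and $h\nu$ are both above $\lambda_0$, so they are comparable. Thus
$h^\epsilon\nu\le\nu$ for some sign $\epsilon$, and $\nu$ is above
$h^{\epsilon j}\beta$ for all $j\ge0$. An upper bound for the finite set
$E_r\nu$ is then an upper bound for $S_r^\epsilon$.
\end{proof}

\begin{lem}\label{Rcovered}
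$\F$ is $\R$--covered.
\end{lem}
\begin{proof}
Suppose not. Reversing the order if necessary, there are incomparable leaves
$\mu,\mu'$ with a common upper bound. A transversal from $\mu'$ to this bound
misses $\mu$, so $\mu'\in\mu^+$. Likewise $\mu\in(\mu')^+$. By (L1),
$$(\mu')^-\subset\mu^+\qquad\text{and}\qquad\mu^-\subset(\mu')^+.$$
By (L2), choose $\gamma\in\Gamma$ with $\gamma\mu<\mu'$. Then
$\gamma(\mu^-)\subset(\mu')^-$. Consequently:
\begin{enumerate}
\item[$(*)$] If $\lambda\in\mu^-$, every path in $L$ from $\lambda$ to
$\gamma\lambda$ contains both $\mu$ and $\mu'$. In particular, $\lambda$ and
$\gamma\lambda$ are incomparable.
\end{enumerate}
Choose $r$ with $\gamma\in\Gamma_r$. Then every conjugate of $\gamma$ lies in
$\Gamma_r$.

\medskip
{\em Case 1: $\F$ does not branch upward.} By lemma~\ref{bounded}, some
$S=S_r^\epsilon$ has an upper bound $\nu$. If $g\in\Gamma_r$, then by
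lemma~\ref{compare} some leaf of $S$ is a lower bound for both $\nu$ and $g\nu$.
So $\nu$ and $g\nu$ are comparable. Choose $\delta\in\Gamma$ with
$\delta\nu<\mu$, and take $g=\delta^{-1}\gamma\delta$. Then $\delta\nu$ and
$\gamma\delta\nu$ are comparable, contradicting $(*)$.

\medskip
{\em Case 2: $\F$ also branches upward.} Let $d(\lambda,\lambda')$ be the least
number of transverse arcs whose images concatenate to a path in $L$ from
$\lambda$ to $\lambda'$. This is a $\Gamma$--invariant metric on $L$. The set
$\beta$ has finite diameter, and so does the totally ordered set
$\langle h\rangle\lambda_0$. Hence $S_r^\pm$ have finite diameter. By
lemma~\ref{compare}, $d(\lambda_0,g\lambda_0)$ is bounded for $g\in\Gamma_r$.

It follows that
$d(\delta\lambda_0,\gamma\delta\lambda_0)
=d(\lambda_0,\delta^{-1}\gamma\delta\lambda_0)$
is bounded for $\delta\in\Gamma$. By (L2), every leaf is within distance $1$ of
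some $\delta\lambda_0$. So $d(\lambda,\gamma\lambda)$ is bounded on all of $L$.
By $(*)$, the function $d(\mu,\cdot)$ is bounded on $\mu^-$.

We show that this is false. Let $\nu,\nu'$ be incomparable leaves with a common
lower bound. As above, $\nu'$ and $(\nu')^+$ lie in $\nu^-$. Using (L2), choose
translates $(\nu_k,\nu_k')$ of $(\nu,\nu')$ and $(\mu_k,\mu_k')$ of $(\mu,\mu')$
with
$$\nu_1<\mu,\qquad \mu_k>\nu_k',\qquad \nu_{k+1}<\mu_k'.$$
By (L1) we get nested half-spaces
$$\mu^-\supset\nu_1^-\supset(\nu_1')^+\supset\mu_1^+\supset(\mu_1')^-
\supset\nu_2^-\supset\cdots,$$
each containing the leaf which defines the next. So a path from $\mu$ to
$\mu_k'$ visits the leaves $\nu_1,\nu_1',\mu_1,\mu_1',\dots,\mu_k,\mu_k'$, and
its first visits occur in this order. These form $2k$ consecutive incomparable
pairs, and no transverse arc contains both members of a pair. Thus
$d(\mu,\mu_k')\ge2k$, although $\mu_k'\in\mu^-$.
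\end{proof}

\begin{thm}\label{coarse}
Let $\F$ be a co-oriented taut foliation which is coarsely transverse to a
skew flow. Then $\F$ is $\R$--covered, and there is a continuous monotone
surjection $\pi\colon L\to\R$ which intertwines the action of $\Gamma$ on $L$
with the skew action. Every leaf of $\F$ is a plane or an annulus, and $\F$ is
not of class $C^2$.
\end{thm}
\begin{proof}
By lemma~\ref{Rcovered}, $L$ is a line. We first show that $\Gamma_r\lambda$ is
bounded for every $r$ and every $\lambda\in L$. By lemma~\ref{bounded}, one of
$S_r^\pm$ has a lower bound $\nu_-$, and one has an upper bound $\nu_+$. By
lemma~\ref{compare}, $g\nu_+>\nu_-$ for all $g\in\Gamma_r$. Choose $\delta$ with
$\delta\nu_+<\lambda$. Then for $g\in\Gamma_r$,
$$g\lambda>\delta(\delta^{-1}g\delta)\nu_+>\delta\nu_-.$$
So $\Gamma_r\lambda$ is bounded below. By symmetry it is bounded above.

By (A1), choose $z\in\Gamma$ with $z(0)>1$. Then $zy>y$ for all $y\in\R$. Fix an
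integer $r\ge z(0)+1$. For $g\in\Gamma$ define the integer $m(g)$ by
$$z^{m(g)}(0)\le g(0)<z^{m(g)+1}(0).$$
Then $g\in z^{m(g)}\Gamma_r=\Gamma_rz^{m(g)}$. If $z$ fixed a leaf $\lambda$,
then $\Gamma\lambda=\Gamma_r\lambda$ would be bounded, contrary to (L2). So,
after reversing the order on $L$ if necessary, $z$ moves every leaf upward.

Define
$$f(y)=\sup\{g\lambda_0:\ g\in\Gamma,\ g(0)\le y\}.$$
The supremum exists, because $m(g)$ is bounded above when $g(0)\le y$, and
$\Gamma_r\lambda_0$ is bounded. The map $f\colon\R\to L$ is nondecreasing and
equivariant. By (L2), its image is unbounded in both directions. The set of
points near which $f$ is constant is open, invariant, and not all of $\R$. By
(A1) it is empty, so $f$ is strictly increasing.

Now put $\pi(\lambda)=\sup\{y:f(y)\le\lambda\}$. This map is nondecreasing and
equivariant, and $\pi f$ is the identity. So $\pi$ is surjective, and therefore
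continuous.

The stabilizer of $\lambda$ is contained in that of $\pi(\lambda)$, which is
trivial or infinite cyclic by (A3). The leaves of $\F$ are orientable and are
covered by planes, so they are planes and annuli.

Finally, suppose $\F$ is $C^2$. A minimal set of $\F$ is a compact leaf, an
exceptional minimal set, or all of $M$. There are no compact leaves. Duminy's
theorem \cite{CC02} says that in a co-orientable $C^2$ foliation of a closed
manifold, the boundary leaves of an exceptional minimal set have a Cantor set
of ends. So there is no exceptional minimal set either, and every
$\Gamma$--orbit in $L$ is dense.

The set of points near which $\pi$ is constant is open, invariant and proper,
so it is empty. Thus $\pi$ is a homeomorphism. But the transverse coordinates
of $\F$ give $L$ a $\Gamma$--invariant $C^2$ structure. This contradicts
proposition~\ref{notC2}.
\end{proof}

\begin{rmk}
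The closest earlier result we know is due to Fenley \cite{Fe05}. He showed that
an $\R$--covered foliation with a transverse pseudo-Anosov flow which is not
regulating is weakly conjugate to an Anosov foliation. Theorem~\ref{coarse}
assumes neither that $\F$ is $\R$--covered nor that it is transverse to the
flow. Neither property is available in advance in the application below.
\end{rmk}

\section{Some contact topology}

We need two results about Reeb flows. The first refines the approximation
theorem of Eliashberg and Thurston \cite{ET98}.

\begin{thm}[Zung {\cite[Theorem 1]{Zu24}}]\label{zung}
Let $\F$ be a co-oriented $C^2$ foliation of a closed oriented $3$--manifold,
with no invariant transverse measure. Then $T\F$ can be perturbed to a positive
contact structure which has a Reeb flow transverse to $\F$.
\end{thm}

The Reeb flow of $\alpha$ is transverse to $\F$ exactly when $d\alpha$ is
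nowhere zero on $T\F$. This is a $C^1$--open condition on $\alpha$. So we may
take $\alpha$ to be smooth. After multiplying by a function close to $1$, we
may also take it to be nondegenerate.

\begin{thm}[Alves \cite{Al16}]\label{alves}
Let $\alpha_0$ be a contact form on a closed $3$--manifold whose Reeb flow is
Anosov, with co-orientable weak foliations. Let $f>0$ be a smooth function
with $f\alpha_0$ nondegenerate. If a primitive free homotopy class contains a
closed Reeb orbit of $\alpha_0$ of period $T$, then it contains a closed Reeb
orbit of $f\alpha_0$ of period at most $2T\max f$.
\end{thm}

This is established in \cite[\S3]{Al16}, in the course of the proof of
Theorem~1 there, for any orbit which represents a nonzero class in cylindrical
contact homology. Here every orbit in a primitive class does so. Indeed,
$\alpha_0$ has no contractible orbits, and all its orbits are positive
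hyperbolic. They therefore have even degree, and the differential vanishes. In
our application $f\alpha_0$ also has no contractible orbits, so only the
invariance of action-filtered cylindrical contact homology in a primitive class
is involved.

\begin{thm}\label{reeb}
Let $\xi$ be a contact structure on a closed hyperbolic $3$--manifold. Suppose
that one Reeb flow $\phi$ of $\xi$ is Anosov with co-orientable weak foliations,
and that another is transverse to a taut foliation $\F$. Then $\F$ is
$\R$--covered, the action on its leaf space is semiconjugate to the action on
the weak stable leaf space of $\phi$, and $\F$ is not of class $C^2$.
\end{thm}
\begin{proof}
Anosov Reeb flows are $\R$--covered, by Barbot \cite{Ba01}, so $\phi$ is a skew
flow. Let the two contact forms be $\alpha_0$ and $f\alpha_0$. Changing the sign
of $f$ and perturbing it, we may assume that $f>0$ and that $f\alpha_0$ is
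nondegenerate. Co-orient $\F$ by the Reeb field $R$ of $f\alpha_0$.

By lemma~\ref{reverse}, a prime closed orbit of $\phi$ lies in a primitive
class. If its period is $T$, theorem~\ref{alves} gives a freely homotopic closed
orbit of $R$ of length at most $CT$, where $C=2\max f\cdot\max|R|$. The same
bound passes to iterates. So $\F$ is coarsely transverse to $\phi$, and
theorem~\ref{coarse} applies.
\end{proof}

\begin{rmk}
Contact homology was used to compare the free homotopy data of Anosov flows by
Barthelm\'e, Bowden and Mann in the appendix to \cite{BM24}; see also
Barthelm\'e \cite{Bar25}. Bowden \cite{Bo16} used contact perturbations to
study taut foliations of Seifert manifolds, including the Anosov foliations of
circle bundles.
\end{rmk}

\section{Surgeries on the figure-eight knot}

Let $M(n)$ be the oriented manifold obtained by $n$--surgery on the
figure-eight knot. The knot is amphichiral, so $M(-n)$ is $M(n)$ with the
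opposite orientation. We have $H_1(M(n);\Z)=\Z/n$. By Thurston \cite{Th79},
$M(n)$ is hyperbolic for $|n|\ge5$.

\begin{thm}[Conway--Min {\cite[Theorem 1.6]{CM20}}]\label{CM}
For each integer $n\ge5$, the manifold $M(-n)$ has exactly one positive
universally tight contact structure, up to isotopy.
\end{thm}

The next lemma assembles known results. The orientation matters for
theorem~\ref{CM}, so we check it directly.

\begin{lem}\label{sign}
For $n\ge5$ there is a positive contact form on $M(-n)$ whose Reeb flow is
Anosov, with co-orientable weak foliations.
\end{lem}
\begin{proof}
The figure-eight knot complement is the suspension of
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ with the orbit of the
origin removed. The local stable manifold of that orbit meets a peripheral
torus in meridians of the knot. The surgery of Goodman and Fried
\cite{Go83,Fr83} (see \cite{Sh20} for the smooth structure) therefore gives an
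Anosov flow on the unoriented manifold $N$ underlying $M(\pm n)$, with the
following properties.
\begin{enumerate}
\item The core $K$ of the filling solid torus is a closed orbit.
\item The fibration $\theta_0\colon N-K\to\R/\Z$ increases along orbits.
\item The meridian $\mathfrak m$ of the knot, oriented so that $\theta_0$ has
degree $1$ on it, is homotopic in the solid torus to $K$, oriented by the flow.
\end{enumerate}
The matrix has positive eigenvalues, so the weak foliations are co-orientable
on $N-K$, and hence on $N$.

Fenley \cite{Fe94} proved that this flow is $\R$--covered, so it is a skew flow.
Marty \cite[Theorem A]{Ma25} proved that every skew flow is orbit equivalent to
a smooth Anosov Reeb flow. So we may assume that the flow is generated by the
Reeb field $X$ of a contact form $\alpha$. The map $\theta_0$ is now only
continuous.

Orient $N$ by $\alpha\wedge d\alpha$, and co-orient the fibers of $\theta_0$ by
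the flow. Let $\mathfrak l$ be the oriented boundary of a fiber in the exterior
of $K$. By amphichirality, this exterior is orientation-preservingly
homeomorphic to the figure-eight exterior in $S^3$, with
$(\mathfrak m,\mathfrak l)$ a standard meridian and longitude. In the solid
torus we have $\mathfrak m=K$ and $\mathfrak l=kK$, where $k=\pm n$. So
$k\mathfrak m-\mathfrak l$ bounds a disk there, and $N=M(-k)$ as an oriented
manifold. It remains to show that $k\ge0$.

Let $\theta\colon N-K\to\R/\Z$ be a smooth map which is homotopic to $\theta_0$
and is linear in the two angular coordinates near $K$. Since $X$ is tangent to
$K$, the function $d\theta(X)$ is bounded. The difference $\theta-\theta_0$ lifts
to a continuous real function on $N-K$. By (2), the time average of
$d\theta(X)$ is therefore nonnegative along every recurrent orbit in $N-K$ for
which it exists. The flow preserves $\alpha\wedge d\alpha$, so Poincar\'e
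recurrence and the ergodic theorem give
$$0\le\int_{N-K}d\theta(X)\,\alpha\wedge d\alpha=\int_{N-K}d\theta\wedge d\alpha
=\int_0^1\Bigl(\int_{\theta^{-1}(t)}d\alpha\Bigr)dt=k\int_K\alpha.$$
The last equality is Stokes' theorem on the regular level sets. Since
$\int_K\alpha>0$, we conclude that $k=n$.
\end{proof}

\begin{thm}\label{main}
Let $n$ be an integer with $|n|\ge5$. The closed hyperbolic $3$--manifold $M(n)$
has a co-orientable taut foliation which is of class $C^{1+a}$ for every
$0<a<1$. It has no co-orientable taut foliation of class $C^2$.
\end{thm}
\begin{proof}
The statement does not involve the orientation, so we work on $M=M(-|n|)$. Let
$\alpha_0$ be the contact form of lemma~\ref{sign}. The weak stable foliation of
its Reeb flow is co-orientable and has no compact leaves, so it is taut. Hurder
and Katok \cite{HK90} proved that the weak foliations of a smooth
volume-preserving Anosov flow on a closed $3$--manifold are $C^{1+a}$ for every
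$a<1$. This gives the first assertion.

Suppose $\F$ is a co-oriented taut $C^2$ foliation of $M$. An invariant
transverse measure would define a class in $H^1(M;\R)$ which is positive on a
closed transversal meeting every leaf. Since $H^1(M;\R)=0$, there is no such
measure. By theorem~\ref{zung}, there is a positive contact form $\alpha$ whose
Reeb flow is transverse to $\F$.

By Novikov's theorem, $\alpha$ has no contractible closed Reeb orbit. Neither
has $\alpha_0$, since closed orbits of an Anosov flow on a $3$--manifold are
essential. The same is then true in every finite cover. By Hofer \cite{Ho93},
every Reeb flow of a closed overtwisted contact $3$--manifold has a contractible
closed orbit. So $\ker\alpha$ and $\ker\alpha_0$ are tight in every finite cover.
Since $\Gamma$ is residually finite, an overtwisted disk in the universal cover
would embed in a finite cover. Hence both structures are universally tight.

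By theorem~\ref{CM} they are isotopic. After moving $\F$ by this isotopy, it is
transverse to a Reeb flow of $\ker\alpha_0$. This contradicts
theorem~\ref{reeb}.
\end{proof}

\begin{cor}
If $n$ is odd and $|n|\ge5$, then every $C^2$ foliation of $M(n)$ has a Reeb
component. In particular, infinitely many closed hyperbolic $3$--manifolds
admit a taut foliation but no taut foliation of class $C^2$.
\end{cor}
\begin{proof}
Here $H^1(M(n);\Z/2)=0$, so every foliation is co-orientable. One without Reeb
components would be taut. The manifolds are distinguished for different $|n|$
by their first homology.
\end{proof}

Some restriction on $n$ is needed. The manifold $M(0)$ fibers over the circle.
For $1\le|n|\le3$, the manifold $M(n)$ is the unit tangent bundle of a
hyperbolic triangle orbifold, and its Anosov foliation is real analytic. We
have not treated the graph manifolds $M(\pm4)$, nor foliations which are not
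co-orientable when $n$ is even.

\end{document}
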